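\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Approximation of closed positive currents by $J$-holomorphic curves in four-manifolds with $b^+=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical theorem of Lelong [L] and Demailly [D] says that every closed positive current of type $(1,1)$ on the complex projective plane is a weak limit of weighted algebraic curves. We ask whether this depends on the integrability of the complex structure, and we show that it does not. If $X$ is a closed symplectic four-manifold with $b^+=1$ and $J$ is any tame almost complex structure, then every closed positive current on $(X,J)$ is a weak limit of weighted closed $J$-holomorphic curves. When $J$ is compatible with the symplectic form, we also construct configurations of points which force the curves through them to equidistribute towards that form. The proof turns Taubes' existence theorem for curves through many points into an inequality between areas and volumes, and then applies this inequality to a smoothing of the current by the heat flow.
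\end{abstract}

\section{Introduction}

A closed holomorphic curve can be viewed as a current by integrating forms over it. Weighted sums of curves, and weak limits of such sums, are closed and positive. It is natural to ask whether every closed positive current arises in this way. We begin with the relevant definitions. Let $(X,J)$ be a closed connected almost complex four-manifold, with $J$ smooth.

\begin{definition}
For a real $2$-form $\theta$, write $\theta\geq 0$ if $\theta(v,Jv)\geq 0$ for all tangent vectors $v$, and $\theta>0$ if the inequality is strict for $v\neq 0$. A current is a continuous linear functional $T$ on smooth real $2$-forms. It is closed if it vanishes on exact forms, and positive if $T(\theta)\geq 0$ whenever $\theta\geq 0$. A $2$-form $\sigma$ is identified with the current $\theta\mapsto\int_X\sigma\wedge\theta$. Currents are given the weak topology.
\end{definition}

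\begin{definition}
An irreducible $J$-curve is the image of a somewhere injective $J$-holomorphic map from a closed connected Riemann surface. A $J$-curve is a finite sum $C=\sum m_iC_i$ of irreducible $J$-curves with positive integer coefficients. It is identified with the current $\theta\mapsto\sum m_i\int_{C_i}\theta$.
\end{definition}

Extending work of Lelong [L], Demailly proved an approximation theorem for divisors in [D]. For surfaces it reads as follows.

\begin{theorem}\label{demailly}
Let $X$ be a smooth complex projective surface. A closed positive current whose class lies in the real span of the N\'eron--Severi group is a limit of positive multiples of algebraic curves.
\end{theorem}

The condition on the class is automatic when $b^+(X)=1$, for example on $\mathbb{P}^2$. This theorem has been refined in several directions, including control of supports ([DS], [Gu]) and equidistribution of random divisors [SZ]. These refinements all concern integrable complex structures. Our question is whether the theorem holds for an almost complex structure $J$ which is only assumed to be tamed by a symplectic form $\w$, meaning that $\w>0$.

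Closed positive currents on almost complex manifolds were introduced by Sullivan [Su], who showed that they are dual to taming forms. The theory of $J$-curves goes back to Gromov [G]. Two constructions relate these subjects. Donaldson [Do] proved that an integral symplectic form is a limit of rescaled symplectic surfaces, but his surfaces are only approximately $J$-holomorphic. Gromov [G] on $\mathbb{P}^2$, and Taubes [T2] for $b^+=1$ and generic $J$, averaged genuine $J$-curves to produce compatible symplectic forms. Their constructions give some closed positive current, rather than one prescribed in advance. A recent preprint [O] shows that a compatible form exists for every tame $J$; we will not use this. To our knowledge, the approximation of a prescribed current by $J$-curves was not known for general $J$, even for a smooth current on $\mathbb{P}^2$. We prove the following theorem.

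\begin{theorem}\label{main}
Let $(X,\w)$ be a closed symplectic four-manifold with $b^+(X)=1$, and let $J$ be any almost complex structure tamed by $\w$. For every closed positive current $T$ on $(X,J)$, there are $J$-curves $C_k$ and positive integers $N_k$ such that $C_k/N_k$ converges to $T$.
\end{theorem}

The structure $J$ need not be generic, and $T$ may be arbitrarily singular. The hypothesis on $b^+$ cannot simply be dropped, since a generic complex torus has a K\"ahler form but no curves. The classical proofs of Theorem \ref{demailly} write $T$ locally as $dd^c$ of a plurisubharmonic function, and then construct holomorphic sections by $L^2$ estimates. For a general $J$ there are no non-constant holomorphic functions, even locally. Moreover, Rosay [R] showed that a $J$-curve need not be the pole set of any $J$-plurisubharmonic function with logarithmic singularities. A different method is therefore needed.

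Our method is to control a curve through the points which it is required to contain. When the current is a compatible symplectic form, this gives a more precise statement.

\begin{theorem}\label{equi}
Suppose that $b^+(X)=1$ and that $\w$ is compatible with $J$. Put $n_k=(2k/[\w]^2)^{1/2}$. For each $k$ there is a non-empty open set $\U_k$ of configurations of $k$ distinct points of $X$ with the following property. If $P_k\in\U_k$, and $C_k$ are $J$-curves containing $P_k$ with $[C_k]/n_k\to[\w]$, then $C_k/n_k\to\w$ as currents. Such curves exist for every choice of the $P_k$.
\end{theorem}

Beiner [B] recently raised the question of equidistribution for the curves which realize Hutchings' alternative ECH capacities [H], as a four-dimensional version of a question of Irie. Corollary \ref{ech} gives a positive answer for suitably placed points when $b^+=1$ and $b_1=0$.

In section 2, we review positive currents and Taubes' existence theorem for $J$-curves. In section 3, we construct the configurations $\U_k$ and prove Theorem \ref{equi}. We also show that an upper bound on the areas of all $J$-curves in a Hermitian metric implies a sharp upper bound on its volume. In section 4, we smooth a current by the heat flow. Non-integrability creates errors, which we bound in terms of Lelong numbers. In section 5, we show that these errors vanish in the limit once the curves contained in the current have been removed. In section 6, we apply the volume bound to the smoothed current and deduce Theorem \ref{main}.

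\section{Positive currents and curves through points}

This section collects background material. From now on, $\w$ tames $J$ and $b^+(X)=1$. Standard facts about $J$-curves can be found in [MS]. In particular, an irreducible $J$-curve has finitely many singular points, and two distinct ones meet in a finite set.

Every $2$-form splits as $\theta=\theta^{1,1}+\theta^a$, where $\theta^{1,1}$ is $J$-invariant and $\theta^a$ is anti-invariant. The wedge product of an invariant form and an anti-invariant form is zero.

\begin{definition}
A Hermitian form is a $J$-invariant $2$-form $\beta>0$, not necessarily closed. It determines the metric $\beta(\cdot,J\cdot)$. We put $F=\w^{1,1}$. Unless stated otherwise, norms, distances, balls and the Hodge star refer to the metric of $F$. Its volume form is $dV=F^2/2$.
\end{definition}

The self-dual forms are the sums $fF+\theta^a$ with $f$ a function. A positive current $T$ vanishes on anti-invariant forms. By the Hahn--Banach and Riesz theorems, it can be written as
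$$T(\theta)=\int\theta(v,Jv)\,dm(v)$$
for a finite positive measure $m$ on the unit tangent bundle. We write $\|T\|$ for the image of $m$ in $X$. Its total mass is $T(F)=T(\w)$. The positive currents of mass at most a given constant form a compact metrizable set. A closed current has a class $[T]\in H^2(X;\R)$, defined by $T(\theta)=[T]\cdot[\theta]$ for closed $\theta$.

Let $\beta$ be a smooth Hermitian form. Its exponential map and a unitary frame at $x$ give coordinates $z\in\C^2$ centered at $x$. In these coordinates the ball $B_\beta(x,r)$ is $\{|z|<r\}$. Let $\w_0$ be the standard symplectic form of $\C^2$. There are constants $r_0,L>0$, independent of $x$, such that for $|z|<r_0$ the ratio of any two of the numbers
$$\beta(v,Jv),\qquad \w_0(v,Jv),\qquad |v\wedge Jv|_{\mathrm{Euclidean}}$$
is at most $1+L|z|$. The following monotonicity property is well known.

\begin{lemma}\label{mono}
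Let $T$ be a closed positive current and let $A(r)=T(1_{\{|z|<r\}}\w_0)$. Then $e^{2Lr}A(r)/r^2$ is non-decreasing on $(0,r_0)$.
\end{lemma}

\begin{proof}
Write $\w_0=d\lambda$ with $|\lambda|=|z|/2$. Let $\chi(r)$ be smooth and non-increasing, constant near $0$, and zero near $r_0$. Since $T(d(\chi(|z|)\lambda))=0$,
$$\int(-\chi')A\,dr=\int\chi\,dA=T(-\chi'\,d|z|\wedge\lambda)\leq\int(-\chi')\frac r2(1+Lr)\,dA.$$
Thus $dA\geq(2/r-2L)A\,dr$ as measures, which is the assertion.
\end{proof}

\begin{definition}
The Lelong number of a closed positive current $T$ at $x$ is $\nu_T(x)=\lim_{r\to0}\|T\|(B(x,r))/\pi r^2$.
\end{definition}

Lemma \ref{mono} with $\beta=F$ shows that this limit exists and is upper semicontinuous in $x$. It also gives a constant $c>0$, independent of $T$ and $x$, with
\begin{equation}\label{ball}
c\,\nu_T(x)\,r^2\leq\|T\|(B(x,r))\leq c^{-1}T(\w)\,r^2\qquad(0<r\leq1).
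\end{equation}
In particular, $\|T\|$ has no atoms. At a smooth point $x$ of a $J$-curve $C$, the lemma gives
\begin{equation}\label{lower}
\int_{C\cap B_\beta(x,r)}\beta\geq e^{-3Lr}\pi r^2\qquad(0<r<r_0).
\end{equation}

\begin{definition}
The forward cone consists of the classes $a\in H^2(X;\R)$ with $a^2>0$ and $a\cdot[\w]>0$.
\end{definition}

\begin{theorem}\label{taubes}
Let $e$ be an integral class in the forward cone and let $0<\eta<1$. For all sufficiently large $n$, every set of at most $\eta n^2e^2/2$ points of $X$ lies on a $J$-curve of class $ne$.
\end{theorem}

This is a weak form of Proposition 2.1 of [T2]. That proposition applies to every tame $J$ and allows $(n^2e^2-nK\cdot e)/2$ points, where $K$ is the canonical class. It rests on [T1] and on wall crossing for the Seiberg--Witten invariants [LL]. See [T3] for a correction to [T2] in the case $b_1=2$. The wall crossing number is always $\pm1$ after $b_1/2$ of the point constraints are traded for a basis of $H_1(X;\Z)$ modulo torsion, and the factor $\eta$ absorbs this loss.

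\begin{corollary}\label{exist}
Let $a$ be in the forward cone, and for each $k$ let $P_k$ be a set of $k$ points. There are $J$-curves $C_k$ containing $P_k$ such that $[C_k]/\sqrt{2k}\to a/\sqrt{a^2}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{taubes} with $n=\lceil(2k/\eta e^2)^{1/2}\rceil$. This gives curves with $[C_k]/\sqrt{2k}\to e/\sqrt{\eta e^2}$. Now let $\eta\to1$ and $e/\sqrt{e^2}\to a/\sqrt{a^2}$, and take a diagonal sequence.
\end{proof}

\section{Construction of configurations that force area}

In this section we choose points so that every curve through them has a large area in every open set. The counting is the same as in the ball packing arguments of Biran [Bi] and Hutchings [H]. Here $J$ is fixed and the form measuring area is not closed, so we use small metric balls in place of symplectic balls. We first treat one ball.

\begin{lemma}\label{local}
Let $\beta$ be a smooth Hermitian form, $x\in X$, $0<r<r_0$, and $m$ a positive integer. There is a non-empty open set of configurations of $m(m+1)/2$ distinct points in $B_\beta(x,r)$ such that every $J$-curve $C$ containing one of them satisfies
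$$\int_{C\cap B_\beta(x,r)}\beta\geq e^{-3Lr}m\pi r^2.$$
\end{lemma}

\begin{proof}
Let $Q=\{(i,j)\in\Z^2: i,j\geq0,\ i+j<m\}\subset\C^2$. No non-zero polynomial of degree less than $m$ vanishes on $Q$. Indeed, such a polynomial has $m$ zeros on the line $z_1=0$, so it is divisible by $z_1$, and we can induct on $m$.

For small $t$, consider the configurations $(p_q)_{q\in Q}$ with $|p_q-tq|<t^2$ in the coordinates centered at $x$. They form a non-empty open set. If the lemma is false, there are $t_k\to0$ and curves $C_k$ which contain such a configuration for $t=t_k$ and violate the inequality. Let $S_k$ be the image of $C_k\cap B_\beta(x,r)$ under $z\mapsto z/t_k$. By Lemma \ref{mono}, the $\w_0$-area of $S_k$ in $\{|z|<\rho\}$ is at most $m'\pi\rho^2$ whenever $t_k\rho<r$, where
$$m'=(1+Lr)e^{-Lr}m<m.$$
The rescaled almost complex structures converge to the standard one. Hence a subsequence of the $S_k$ converges to a closed positive $(1,1)$-current $S$ on the standard $\C^2$, and $S$ obeys the same area bound for all $\rho$.

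Let $p$ be a point of $Q$ or of the support of $S$. Then $p$ is a limit of smooth points of $S_k$. Rescaling (\ref{lower}) shows that $S$ has area at least $\pi\rho^2$ in the closed ball of radius $\rho$ about $p$, for every $\rho$. Therefore the support $Z$ of $S$ contains $Q$, and $Z$ is exactly the set where $S$ has Lelong number at least $1$.

By Siu's theorem [Si], the upper level sets of Lelong numbers are proper analytic subsets, and a closed positive current dominates each curve weighted by its generic Lelong number along that curve. Since $S$ has no atoms, $Z$ has no isolated points. So $Z$ is an analytic curve whose area in $\{|z|<\rho\}$ is at most $m'\pi\rho^2$. By Stoll's theorem [St], such a curve is algebraic of degree at most $m'$. This contradicts $Q\subset Z$.
\end{proof}

\begin{theorem}\label{points}
Let $\beta$ be a smooth Hermitian form. Put $V=\int_X\beta^2$ and $n_k=(2k/V)^{1/2}$. There are non-empty open sets $\U_k$ of configurations of $k$ distinct points such that
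$$\liminf_{k\to\infty}\frac1{n_k}\int_{C_k}f\beta\geq\int_Xf\beta^2$$
whenever $f\geq0$ is continuous and $C_k$ is a $J$-curve containing a configuration in $\U_k$.
\end{theorem}

\begin{proof}
Fix a large integer $l$. By the Vitali covering theorem, there are finitely many disjoint balls $B_j=B_\beta(x_j,r_j)$ with $r_j<1/l$, whose complement has $\beta^2$-measure less than $1/l$. Note that
$$\int_{B_j}\beta^2=(\pi r_j^2)^2(1+O(1/l)).$$
We can therefore choose positive numbers $\eta_l\to1$ with $\eta_l^2\sum_j(\pi r_j^2)^2<V$. Put $m_j=\lceil\eta_ln_k\pi r_j^2\rceil$. Since $k=n_k^2V/2$, we have $\sum_jm_j(m_j+1)/2\leq k$ for all $k$ beyond some $k_l$. We may assume that the $k_l$ are strictly increasing.

For $k_l\leq k<k_{l+1}$, define $\U_k$ by placing in each $B_j$ a configuration from Lemma \ref{local} with $m=m_j$, and placing the remaining points arbitrarily. The finitely many remaining $\U_k$ can be chosen arbitrarily. A curve $C_k$ as in the statement then satisfies
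$$\frac1{n_k}\int_{C_k}f\beta\geq\eta_le^{-3L/l}\sum_j(\pi r_j^2)^2\inf_{B_j}f.$$
The right side converges to $\int_Xf\beta^2$ as $l\to\infty$.
\end{proof}

The next theorem is the only result of this section needed for Theorem \ref{main}.

\begin{theorem}\label{volume}
Let $\beta$ be a continuous Hermitian form and let $a$ be in the forward cone. If $\int_C\beta\leq a\cdot[C]$ for every $J$-curve $C$, then $\int_X\beta^2\leq a^2$.
\end{theorem}

\begin{proof}
We can approximate $\beta$ uniformly from below by smooth Hermitian forms, so assume that it is smooth. Choose $P_k\in\U_k$ as in Theorem \ref{points}, and curves $C_k$ as in Corollary \ref{exist}. Then
$$\sqrt V\leq\liminf_{k\to\infty}\frac1{\sqrt{2k}}\int_{C_k}\beta\leq\lim_{k\to\infty}\frac{a\cdot[C_k]}{\sqrt{2k}}=\sqrt{a^2}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
Use the sets $\U_k$ of Theorem \ref{points} with $\beta=\w=F$. Curves with the stated properties exist by Corollary \ref{exist}. The currents $C_k/n_k$ have bounded mass. Let $S$ be the limit of a subsequence. Then $[S]=[\w]$, and $S(f\w)\geq\int f\w^2$ for all $f\geq0$. Equality holds for $f=1$, and hence for all $f$. It follows that $S-\w$ vanishes on all self-dual forms. It also vanishes on all closed forms.

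By Hodge theory, any $2$-form is the sum of a closed form and a form $*d\alpha$. We have $*d\alpha=(d\alpha+*d\alpha)-d\alpha$, which is the difference of a self-dual form and a closed form. Thus $S=\w$.
\end{proof}

The capacity $c_k^{\mathrm{Alt}}(X,\w)$ of [H] is the supremum, over compatible almost complex structures and sets of $k$ points, of the least area of a curve through the points.

\begin{corollary}\label{ech}
Let $J$ be a generic $\w$-compatible almost complex structure and let $P_k\in\U_k$ be generic. If $C_k$ is any $J$-curve of least area through $P_k$, then $C_k/n_k\to\w$. If moreover $b_1(X)=0$, the area of $C_k$ equals $c_k^{\mathrm{Alt}}(X,\w)$ for all large $k$.
\end{corollary}

\begin{proof}
A curve of least area exists by Gromov compactness, and it has no multiple components. By genericity, the index formula and the adjunction inequality, an irreducible curve of class $A$ through $j$ of the points satisfies $A^2-K\cdot A\geq2j$. Positivity of intersections then gives $[C_k]^2-K\cdot[C_k]\geq2k$.

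By Corollary \ref{exist}, the area of $C_k$ is at most $(1+o(1))n_k[\w]^2$. So the classes $[C_k]/n_k$ are bounded, and any limit $b$ satisfies
$$b^2\geq[\w]^2,\qquad 0\leq b\cdot[\w]\leq[\w]^2.$$
The intersection form is negative definite on the orthogonal complement of $[\w]$, so $b=[\w]$. Theorem \ref{equi} now applies.

For large $k$ we have $[C_k]\cdot[\w]>K\cdot[\w]$. If $b_1=0$, wall crossing [LL] shows that $[C_k]$ has non-zero Seiberg--Witten invariant in the chamber determined by $\w$. By [T1], this class is then represented by a curve through any $k$ points, for any compatible structure. Hence $c_k^{\mathrm{Alt}}(X,\w)\leq[C_k]\cdot[\w]$. The opposite inequality holds by definition.
\end{proof}

\section{Properties of the heat flow}

The purpose of this section is to smooth a closed positive current while keeping it closed. The smoothing will be neither $J$-invariant nor positive, and we estimate both defects. Taubes [T2] estimated the anti-invariant part of a smoothing for currents with bounded coefficients. In the integrable case, the principle that Lelong numbers control the loss of positivity is due to Demailly [D2].

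Fix a closed positive current $T$ and write $\nu=\nu_T$. In this section and the next, $A\lesssim B$ means that $A$ is at most a constant times $B$, where the constant depends only on $X$, $\w$, $J$ and $T$. We view $T$ as a $2$-form with measure coefficients. Thus $T=\tau\|T\|$, where $\tau(y)\geq0$ is $J$-invariant and $\langle\tau,F\rangle=1$.

\begin{definition}
Let $\Delta=dd^*+d^*d$. For $0<t\leq2$, put $T_t=e^{-t\Delta}T$, $f_t=\langle T_t,F\rangle$, and
$$h_t(x)=t+\frac1t\int_Xe^{-\operatorname{dist}(x,y)^2/8t}\,d\|T\|(y).$$
\end{definition}

The forms $T_t$ are smooth and closed. They represent $[T]$ and converge to $T$ as $t\to0$.

\begin{lemma}\label{heat}
There are constants $c_0,c_1>0$ such that the following hold.
\begin{enumerate}
\item[(a)] We have $h_t\lesssim1$, $\int h_t\,dV\lesssim t$, and $h_t(x)\to8\pi\nu(x)$ as $t\to0$. If $\nu(x)<\e$, then $x$ has a neighborhood on which $h_t\lesssim\e$ for all small $t$.
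\item[(b)] We have $|T_t|+|\nabla T_t^a|\lesssim h_t/t$ and $|T_t^a|\lesssim h_t/\sqrt t$.
\item[(c)] We have $T_t+c_0h_tF\geq0$.
\item[(d)] We have $h_{t/2}/t\lesssim f_t+c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives
$$h_t(x)=t+\int_0^\infty\|T\|(B(x,r))\,\frac r{4t^2}\,e^{-r^2/8t}\,dr.$$
The pointwise bound and the limit in (a) follow from this and (\ref{ball}). The integral bound follows from Fubini's theorem. If $\nu(x)<\e$, choose $\rho$ small with $\|T\|(B(x,2\rho))\leq4\pi\e\rho^2$. Lemma \ref{mono} gives $\|T\|(B(x',r))\lesssim\e r^2$ for $x'\in B(x,\rho)$ and $r\leq\rho$. The part of the integral with $r>\rho$ tends to zero uniformly. This proves (a).

Write $\delta=\operatorname{dist}(x,y)$. By the standard expansion ([BGV], chapter 2), the heat kernel on $2$-forms is
$$(4\pi t)^{-2}e^{-\delta^2/4t}\big(\Phi(x,y)+t\Psi(t,x,y)\big)+O_{C^1}(t).$$
Here $\Phi$ and $\Psi$ are smooth, up to $t=0$, and are supported near the diagonal. The tensor $\Phi$ is parallel transport along the short geodesic, multiplied by a non-negative function which equals $1$ on the diagonal. We will use repeatedly that $\delta^je^{-\delta^2/4t}\lesssim t^{j/2}e^{-\delta^2/8t}$ for $j=0,1,2$.

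The bound on $|T_t|$ is immediate. The component of $\Phi$ which maps invariant forms at $y$ to anti-invariant forms at $x$ is smooth and vanishes on the diagonal. So, apart from the remainder, the kernels which give $T_t^a$ and $\nabla T_t^a$ are bounded by constant multiples of
$$t^{-2}e^{-\delta^2/4t}(\delta+t)\qquad\text{and}\qquad t^{-2}e^{-\delta^2/4t}(1+\delta^2/t).$$
The remainder is harmless because $h_t\geq t$. This proves (b).

The form $\tau(y)$ is a convex combination of forms $\alpha_1\wedge\alpha_2$, where $\alpha_1+i\alpha_2$ is complex linear and $|\alpha_1|=|\alpha_2|=1$. Let $v$ be a unit vector at $x$, and let $v',v''$ be the parallel transports of $v,Jv$ to $y$. Then $v''=Jv'+O(\delta)$. With $p=|\alpha_1(v')+i\alpha_2(v')|$, we get
$$(\alpha_1\wedge\alpha_2)(v',v'')=p^2+O(p\delta)\geq-O(\delta^2).$$
Consequently
$$-T_t(v,Jv)\lesssim t+\int t^{-2}e^{-\delta^2/4t}(\delta^2+t)\,d\|T\|\lesssim h_t,$$
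which is (c).

Finally, $\langle\Phi\tau,F\rangle\geq1/2$ on a fixed neighborhood of the diagonal. The complement of this neighborhood contributes a bounded amount to $f_t$, and so does the term $t\Psi$, by (a). Thus
$$f_t\geq\frac12(4\pi t)^{-2}\int e^{-\delta^2/4t}\,d\|T\|-O(1),$$
which gives (d).
\end{proof}

The next lemma is a substitute for a potential of $T$. We write $d^cU=-dU\circ J$.

\begin{lemma}\label{potential}
For $0<t\leq1/2$, let $H_t=\int_t^1h_s\,ds/s$. There are smooth functions $U_t$, smooth $1$-forms $b_t$, and a constant $c_2\geq1$ such that
$$T_t=T_2-dd^cU_t+db_t,\qquad H_t\lesssim U_t\lesssim H_t,\qquad|b_t|\leq c_2U_t.$$
\end{lemma}

\begin{proof}
Put $U_t=\int_t^2(f_s+c_1)\,ds$. Parts (b) and (d) of Lemma \ref{heat}, together with $H_t\geq1/2$, show that $U_t$ and $H_t$ are comparable.

Since $T_s$ is closed, the heat equation gives $T_t=T_2+d\int_t^2d^*T_s\,ds$. The self-dual part of $T_s$ is $f_sF/2+T_s^a$, so $*T_s=f_sF+2T_s^a-T_s$. We also have $*(\alpha\wedge F)=-\alpha\circ J$ for every $1$-form $\alpha$. Therefore
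$$d^*T_s=-*d*T_s=-d^cf_s-*(f_s\,dF+2\,dT_s^a).$$
Let $b_t=-\int_t^2*(f_s\,dF+2\,dT_s^a)\,ds$. By Lemma \ref{heat}(b), $|b_t|\lesssim H_t\lesssim U_t$.
\end{proof}

\begin{definition}
A closed positive current $T$ is diffuse if the set $\{\nu_T\geq\e\}$ is finite for every $\e>0$.
\end{definition}

\begin{lemma}\label{small}
Suppose that $T$ is diffuse. Then $t^{-1}\int h_t^2\,dV\to0$ as $t\to0$. Moreover, there are numbers $\kappa_t\to0$ such that $\int_Ch_tF\leq\kappa_t\int_C\w$ for every $J$-curve $C$.
\end{lemma}

\begin{proof}
We have
$$\frac1t\int h_t^2\,dV=\int h_t\,dV+\int\left(\frac1{t^2}\int e^{-\operatorname{dist}(x,y)^2/8t}h_t(x)\,dV(x)\right)d\|T\|(y).$$
By Lemma \ref{heat}(a), the first term tends to zero. The expression in parentheses is bounded, and tends to zero wherever $\nu(y)=0$. The other points $y$ form a countable set, which is $\|T\|$-null. The first claim follows by dominated convergence.

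Fix $\e>0$ and let $E=\{\nu\geq\e\}$. Outside the $\rho$-neighborhood of $E$, Lemma \ref{heat}(a) and compactness give $h_t\lesssim\e$ for all small $t$. Inside this neighborhood we use $h_t\lesssim1$ and apply (\ref{ball}) to $C$. Thus, for all small $t$ and all $C$,
$$\int_Ch_tF\lesssim(\e+|E|\rho^2)\int_C\w.$$
Choosing $\rho$ with $|E|\rho^2\leq\e$ proves the second claim.
\end{proof}

\section{Intersection of a current with a curve}

The goal of this section is to write any closed positive current as a sum of curves and a diffuse current. In the integrable case this is Siu's decomposition [Si]. Elkhadhra [E] studied the restriction of a current to a $J$-analytic set, and a decomposition on tamed four-manifolds is discussed in Appendix B of [TWZZ]. We give an independent proof in the form that we need. It is based on the following version of B\'ezout's inequality.

\begin{theorem}\label{bezout}
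Let $T$ be a closed positive current. There is a constant $c_3>0$ such that every irreducible $J$-curve $C$ satisfies at least one of the following.
\begin{enumerate}
\item[(i)] The current $T-\e C$ is positive for some $\e>0$.
\item[(ii)] For every finite, possibly empty, set $E\subset C$, we have $[T]\cdot[C]\geq c_3\sum_{x\in E}\nu_T(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u:\Sigma\to X$ be the somewhere injective parameterization of $C$, and let $N=\nu\circ u$. Write $u^*T_t=\mu_t^+-\mu_t^-$ as the difference of its positive and negative parts. By Lemma \ref{heat}(c),
\begin{equation}\label{parts}
\mu_t^-\leq c_0\,u^*(h_tF),\qquad\mu_t^+(\Sigma)-\mu_t^-(\Sigma)=[T]\cdot[C].
\end{equation}
In particular, both measures have mass bounded independently of $t$.

Call a holomorphic coordinate disk $D=\{|\zeta|\leq1\}$ in $\Sigma$ small if $|du|\leq1/c_2$ in the coordinate $\zeta$. Every point is the center of such disks, of arbitrarily small diameter. A round subdisk of a small disk is small after its coordinate is rescaled.

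On a small disk, let $v_t(r)$ and $\bar N(r)$ be the averages of $U_t\circ u$ and $N$ over the circle $|\zeta|=r$. Since $u$ is $J$-holomorphic, the integral of $u^*d^cU_t$ over this circle is $2\pi rv_t'(r)$. The integral of $u^*b_t$ is at most $2\pi rv_t(r)$ in absolute value. Lemma \ref{potential} and Stokes' theorem therefore give
\begin{equation}\label{ode}
\left|v_t'(r)+\frac{M_t(r)}{2\pi r}\right|\leq v_t(r),\qquad\text{where } M_t(r)=\int_{|\zeta|<r}u^*(T_t-T_2).
\end{equation}
Put $\ell=\log(1/t)$. By Lemma \ref{heat}(a), $H_t/\ell$ is bounded and converges pointwise to $8\pi\nu$. Hence, for each fixed $r$,
\begin{equation}\label{means}
\bar N(r)\lesssim\liminf_{t\to0}\frac{v_t(r)}\ell\leq\limsup_{t\to0}\frac{v_t(r)}\ell\lesssim\bar N(r).
\end{equation}

The proof has three steps. In step 1, we show that $N$ is either bounded below by a positive constant or zero almost everywhere. In steps 2 and 3, we show that these cases lead to (i) and (ii) respectively.

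\medskip
\noindent Step 1:

Let $M$ be a bound for $|M_t(r)|$ which is independent of $t$ and $r$. Integrating (\ref{ode}) gives
$$v_t(r')\leq e\left(v_t(r)+\frac M{2\pi}\log\frac{r'}r\right)\qquad(0<r<r'\leq1).$$
Divide by $\ell$ and use (\ref{means}) to get $\bar N(r')\lesssim\bar N(r)$. Now let $r\to0$. Since $N$ is upper semicontinuous, $\bar N(r')\lesssim N(0)$. Thus the value of $N$ at the center of a small disk is at least a fixed positive multiple of its average over the disk.

Suppose that $N$ has positive integral over every neighborhood of a point $p$. Apply the last inequality to small disks of a fixed radius centered at points close to $p$. It shows that $N$ has a positive lower bound near $p$. The set of such points $p$ is therefore open, and it is closed by its definition. If it is empty, then $N=0$ almost everywhere. Otherwise it is all of $\Sigma$, and $N$ has a positive lower bound by compactness.

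\medskip
\noindent Step 2:

Suppose that $\nu$ has a positive lower bound on $C$. By the density theorem ([F], 2.10.19), there is an $\e>0$ such that $\|T\|$ dominates $\e$ times the area measure of $C$. To obtain (i), it remains to check that the complex lines of $T$ over $C$ are tangent to $C$. The singular points of $C$ carry no mass.

Near a smooth point, write $C=\{w=0\}$, where $w=(w_1,w_2)$ is a submersion to $\R^2$. Let $\chi$ be a compactly supported cutoff function on $\R^2$ which equals $1$ near $0$. Let $\alpha$ be a $1$-form supported near the point. As $\delta\to0$, the exact forms $d(\chi(w/\delta)w_i\alpha)$ stay bounded and converge pointwise to $1_C\,dw_i\wedge\alpha$. Hence $T(1_C\,dw_i\wedge\alpha)=0$. Take $\alpha=\phi\,d^cw_i$ with $\phi\geq0$. This gives
$$\int1_C\,\phi\,\big(dw_i(v)^2+dw_i(Jv)^2\big)\,dm(v)=0\qquad(i=1,2),$$
which is the required tangency.

\medskip
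\noindent Step 3:

Suppose that $N=0$ almost everywhere. By (\ref{parts}) and dominated convergence, $\mu_t^-(\Sigma)\to0$. So $\mu_t^+(\Sigma)\to[T]\cdot[C]$.

Fix $\e>0$. Choose disjoint small disks $D_x$, one centered at a preimage of each $x\in E$, with $\int_{D_x}|u^*T_2|\leq\e$. On $D_x$, pick $r\in(0,1)$ with $\bar N(r)=0$. We have $M_t\leq\mu_t^+(D_x)+\e$. Integrating (\ref{ode}) from the radius $t$ to the radius $r$ gives
\begin{equation}\label{upper}
v_t(t)\leq e\,v_t(r)+\frac e{2\pi}\big(\mu_t^+(D_x)+\e\big)\ell.
\end{equation}
If $|\zeta|=t$ and $t\leq s\leq1$, then $u(\zeta)$ is within distance $\sqrt s$ of $x$. By (\ref{ball}),
$$\nu(x)\lesssim s^{-1}\|T\|(B(x,\sqrt s))\lesssim h_s(u(\zeta)).$$
Lemma \ref{potential} now gives $\nu(x)\ell\lesssim v_t(t)$. On the other hand, $v_t(r)/\ell\to0$ by (\ref{means}). Dividing (\ref{upper}) by $\ell$, we obtain
$$\liminf_{t\to0}\mu_t^+(D_x)\geq c_3\nu(x)-\e,$$
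with $c_3>0$ independent of $C$ and $E$. Summing over $x\in E$ and letting $\e\to0$ proves (ii).
\end{proof}

\begin{corollary}\label{siu}
Every closed positive current can be written as $T=\sum_i\lambda_iC_i+R$. Here the $C_i$ are at most countably many irreducible $J$-curves, $\lambda_i>0$, the sum converges in mass, and $R$ is a diffuse closed positive current.
\end{corollary}

\begin{proof}
For an irreducible curve $C$, let $\lambda_C$ be the largest number such that $T-\lambda_CC$ is positive. Distinct irreducible curves meet in finite sets, so their currents are mutually singular. It follows that $T-\sum\lambda_CC$ is positive for every finite sum over distinct curves. Hence $\sum_C\lambda_C\int_C\w\leq T(\w)$, and $R=T-\sum_C\lambda_CC$ is closed and positive.

By maximality of the $\lambda_C$, alternative (i) of Theorem \ref{bezout} never holds for $R$. Suppose that $\{\nu_R\geq\e\}$ is infinite, and let $P_k$ consist of $k$ of its points. By Corollary \ref{exist}, there are $J$-curves $C_k$ through $P_k$ whose classes are $O(\sqrt k)$. Applying (ii) to each component gives
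$$c_3\e k\leq[R]\cdot[C_k]=O(\sqrt k).$$
This is impossible for large $k$.
\end{proof}

\section{Comparison between currents and curves}

In section 3, we showed that areas of curves control volume. In sections 4 and 5, we showed that a current from which all curves have been removed can be smoothed with negligible errors. We now combine these facts. The idea is that the value of a current on a form $\theta$ is, up to a factor of two, the first variation of its volume in the direction $\theta$.

\begin{theorem}\label{dual}
Let $\theta$ be a smooth $2$-form, not necessarily closed, such that $\int_C\theta\leq0$ for every $J$-curve $C$. Then $T(\theta)\leq0$ for every closed positive current $T$.
\end{theorem}

\begin{proof}
By Corollary \ref{siu}, we may assume that $T$ is diffuse. After replacing $\theta$ by a small positive multiple of $\theta^{1,1}$, we may also assume that $\theta$ is $J$-invariant and $F+\theta>0$. Let
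$$\gamma_t=T_t^{1,1}+c_0h_tF.$$
By Lemma \ref{heat}, $\gamma_t\geq0$ and $\gamma_t\to T$ as $t\to0$. Since $T_t^a$ is self-dual,
$$\int_X\gamma_t^2=[T]^2-\int_X|T_t^a|^2\,dV+2c_0\int_Xh_tf_t\,dV+2c_0^2\int_Xh_t^2\,dV.$$
By Lemma \ref{heat}(b), each of the last three integrals is bounded by a constant times $t^{-1}\int h_t^2\,dV$. Lemma \ref{small} therefore gives $\int\gamma_t^2\to[T]^2$. In particular, $[T]^2\geq0$.

Fix $\e>0$ and put
$$\beta_t=\gamma_t+\e(F+\theta),\qquad a_t=[T]+(\e+c_0\kappa_t)[\w].$$
Then $\beta_t$ is a continuous Hermitian form. The class $a_t$ lies in the forward cone, because $[T]^2\geq0$ and $[T]\cdot[\w]\geq0$. For every $J$-curve $C$, Lemma \ref{small} and the hypothesis on $\theta$ give
$$\int_C\beta_t=[T]\cdot[C]+c_0\int_Ch_tF+\e\int_C\w+\e\int_C\theta\leq a_t\cdot[C].$$
Theorem \ref{volume} implies that $\int\beta_t^2\leq a_t^2$. Letting $t\to0$, we get
$$[T]^2+2\e\,T(F+\theta)+\e^2\int_X(F+\theta)^2\leq[T]^2+2\e\,T(\w)+\e^2[\w]^2.$$
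Since $T(F)=T(\w)$, it follows that $2T(\theta)\leq\e[\w]^2$. As $\e$ is arbitrary, $T(\theta)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal K$ be the closure of the set of currents $C/N$, where $C$ is a $J$-curve and $N$ is a positive integer. This is a closed convex cone. Suppose that a closed positive current $T$ is not in $\mathcal K$. By the Hahn--Banach theorem, there is a smooth form $\theta$ such that $S(\theta)\leq0$ for all $S\in\mathcal K$ and $T(\theta)>0$. This contradicts Theorem \ref{dual}, so $T\in\mathcal K$. Mass is continuous on positive currents, and sets of positive currents of bounded mass are metrizable. Hence $T$ is the limit of a sequence $C_k/N_k$.
\end{proof}

Combining this with Sullivan's duality argument [Su] shows that closed curves detect pointwise positivity, even for forms which are not closed.

\begin{corollary}\label{livsic}
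For a smooth $2$-form $\theta$, the following are equivalent.
\begin{enumerate}
\item[(i)] There is an $\e>0$ such that $\int_C\theta\geq\e\int_C\w$ for every $J$-curve $C$.
\item[(ii)] There is a $1$-form $\alpha$ such that $\theta+d\alpha>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (ii) implies (i) by compactness of $X$ and Stokes' theorem. Assume (i). By Theorem \ref{main}, $T(\theta)\geq\e T(\w)>0$ for every non-zero closed positive current $T$. If (ii) fails, the affine space of forms $\theta+d\alpha$ misses the open convex cone of positive forms. A functional separating them is a non-zero closed positive current with $T(\theta)\leq0$, which is a contradiction.
\end{proof}

\paragraph{Remark}
For closed $\theta$, Corollary \ref{livsic} says that a class contains a taming form exactly when it is positive on every non-zero class in the closure of the cone of curves. This is the Kleiman type duality considered in [Z]. In the proof of Theorem \ref{main}, the hypothesis $b^+=1$ enters only through Theorem \ref{taubes}. When $b^+>1$, some condition on the class $[T]$ is needed, as it is in Theorem \ref{demailly}. We do not treat that case.

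\paragraph{References}
\begin{description}
\item[{[B]}] Beiner G.: The ECH and alternative ECH capacities of closed symplectic 4-manifolds. arXiv:2608.19042 (2026).

\item[{[BGV]}] Berline N., Getzler E., Vergne M.: Heat kernels and Dirac operators. Springer, 1992.

\item[{[Bi]}] Biran P.: Symplectic packing in dimension 4. Geom. Funct. Anal. 7, 420--437 (1997).

\item[{[D]}] Demailly J.-P.: Courants positifs extr\^emaux et conjecture de Hodge. Invent. Math. 69, 347--374 (1982).

\item[{[D2]}] Demailly J.-P.: Regularization of closed positive currents and intersection theory. J. Algebraic Geom. 1, 361--409 (1992).

\item[{[Do]}] Donaldson S. K.: Symplectic submanifolds and almost-complex geometry. J. Differential Geom. 44, 666--705 (1996).

\item[{[DS]}] Duval J., Sibony N.: Polynomial convexity, rational convexity, and currents. Duke Math. J. 79, 487--513 (1995).

\item[{[E]}] Elkhadhra F.: Poincar\'e--Lelong formula, $J$-analytic subsets and Lelong numbers of currents on almost complex manifolds. arXiv:1211.0106 (2012).

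\item[{[F]}] Federer H.: Geometric measure theory. Springer, 1969.

\item[{[G]}] Gromov M.: Pseudo holomorphic curves in symplectic manifolds. Invent. Math. 82, 307--347 (1985).

\item[{[Gu]}] Guedj V.: Approximation of currents on complex manifolds. Math. Ann. 313, 437--474 (1999).

\item[{[H]}] Hutchings M.: An elementary alternative to ECH capacities. Proc. Natl. Acad. Sci. USA 119 (2022).

\item[{[L]}] Lelong P.: \'El\'ements extr\'emaux sur le c\^one des courants positifs ferm\'es. S\'eminaire Pierre Lelong 1971--1972, Lecture Notes in Math. 332, Springer, 1973.

\item[{[LL]}] Li T.-J., Liu A.-K.: Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$. J. Differential Geom. 58, 331--370 (2001).

\item[{[MS]}] McDuff D., Salamon D.: $J$-holomorphic curves and symplectic topology. Second edition, Amer. Math. Soc., 2012.

\item[{[O]}] OpenAI: Taming implies compatibility on four-manifolds. Preprint, github.com/openai/math (2026).

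\item[{[R]}] Rosay J.-P.: Pluri-polarity in almost complex structures. arXiv:0902.4452 (2009).

\item[{[Si]}] Siu Y.-T.: Analyticity of sets associated to Lelong numbers and the extension of closed positive currents. Invent. Math. 27, 53--156 (1974).

\item[{[St]}] Stoll W.: The growth of the area of a transcendental analytic set I, II. Math. Ann. 156, 47--78 and 144--170 (1964).

\item[{[Su]}] Sullivan D.: Cycles for the dynamical study of foliated manifolds and complex manifolds. Invent. Math. 36, 225--255 (1976).

\item[{[SZ]}] Shiffman B., Zelditch S.: Distribution of zeros of random and quantum chaotic sections of positive line bundles. Comm. Math. Phys. 200, 661--683 (1999).

\item[{[T1]}] Taubes C. H.: SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves. J. Amer. Math. Soc. 9, 845--918 (1996).

\item[{[T2]}] Taubes C. H.: Tamed to compatible: symplectic forms via moduli space integration. J. Symplectic Geom. 9, 161--250 (2011).

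\item[{[T3]}] Taubes C. H.: Tamed to compatible when $b^{2+}=1$ and $b^1=2$. arXiv:1708.04279 (2017).

\item[{[TWZZ]}] Tan Q., Wang H., Zhou J., Zhu P.: On tamed almost complex four manifolds. arXiv:1712.02948 (2017).

\item[{[Z]}] Zhang W.: The curve cone of almost complex 4-manifolds. arXiv:1501.06744 (2015).
\end{description}

\end{document}
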